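\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm,esint,enumerate,mathtools}

\newcommand{\R}{{\mathbb R}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\e}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{step}{Step}
\numberwithin{equation}{section}

\title[The projected image in every dimension]{Optimal regularity of the projected image\\ of constraint maps in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Near its free boundary, a continuous constraint map is described by its distance to the constraint and by its projection onto it. Figalli, Kim and Shahgholian showed that the projection is in general no better than $C^{2,1}$, that its third derivatives lie in $BMO$, and that they are bounded in two dimensions. We prove that the projection is of class $C^{2,1}$ in every dimension, with no hypothesis on the free boundary. The result covers all continuous weak solutions, including leaky maps, and all targets of class $C^{3,1}$, which is sharp in the H\"older scale. We also find the third-order expansion of the projection at every free boundary point. The main ingredient is a uniform estimate for the scalar obstacle problem: seen from any free boundary point, the contact set is a (possibly empty) half-ball, up to an error that is summable over all scales.
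\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

The purpose of this paper is to settle the optimal regularity of the projected image of a constraint map.

Let $\Omega\subset\R^n$ be a bounded domain and let $M\subset\R^m$ be a smooth open set. A \emph{local constraint map} is a map that minimizes
$$
\int_\Omega|Du|^2\,dx,\qquad u\in W^{1,2}(\Omega;\overline M),
$$
under compactly supported perturbations. By the work of Duzaar and Fuchs \cite{Duz,DF}, such a map is continuous outside a closed set $S$ with $\dim_H(S)\le n-3$, and it is a distributional solution of
\begin{equation}\label{eq:main}
\Delta u=A_u(Du,Du)\chi_{\{u\in\partial M\}},
\end{equation}
where $A$ is the second fundamental form of $\partial M$. We refer to \cite{FGKS1,FGKS2} for the history of the problem and for the interplay between $S$ and the free boundary. Here we work away from $S$.

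Close to $\partial M$, the map $u$ is determined by the \emph{distance part} $\rho\circ u$ and the \emph{projected image} $\Pi\circ u$, where $\rho$ is the signed distance to $\partial M$ and $\Pi$ is the nearest point projection. The distance part solves a scalar obstacle problem, and so $u$ is in general no better than $C^{1,1}$. This regularity was proved by Figalli, Kim and Shahgholian \cite{FKS}, and Liu \cite{Liu} has recently extended it to targets of class $C^{1,1}$.

The projected image gains one derivative. Its study began in \cite{FKS}, where the following is shown for smooth targets. There is a constraint map with $\Pi\circ u\in C^{2,1}\setminus C^3$. In every dimension, $D^3(\Pi\circ u)$ is locally in $BMO$, and it is bounded near regular free boundary points. Finally, $\Pi\circ u\in C^{2,1}_{loc}$ if $n=2$. The last result rests on the explicit form of the global solutions of the planar obstacle problem, and on a theorem of Eberle and Serra, quoted in \cite{FKS}, which approximates local solutions by global ones at a H\"older rate. The case $n\ge3$ was left open, and the optimal regularity of $\Pi\circ u$ appears again among the open problems of the survey \cite[Sections 1 and 7]{FGKS2}. We are not aware of any later progress on it.

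The difficulty comes from singular free boundary points. When $n\ge3$, the known rate of convergence to the blowup at such points is logarithmic \cite{CSV}, and a H\"older rate is false in general \cite{FS}. Moreover, a bound on $D^3(\Pi\circ u)$ has to be uniform along regular points that approach the singular set.

We prove that $\Pi\circ u\in C^{2,1}_{loc}$ in all dimensions. The proof needs no rate of convergence at singular points, and the only global solutions it uses are the homogeneous ones. It also uses neither the minimality of $u$ nor the constraint $u\in\overline M$. Thus it applies to the \emph{leaky maps} of \cite[Appendix A]{FKS}, that is, to solutions of \eqref{eq:main} that may cross $\partial M$. For these, the question was left open in \cite{FKS} even in the plane.

\medskip

The paper is arranged as follows. Section \ref{sec:main} contains the statements, an outline of the method, and an example. Section \ref{sec:prelim} fixes the notation and lists the results that we quote. In Section \ref{sec:contact} we prove the estimate on the contact set, Theorem \ref{thm:contact}. In Section \ref{sec:proj} we deduce Theorems \ref{thm:C21} and \ref{thm:exp}. An elementary lemma on potentials is postponed to Appendix \ref{app:pot}.

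\section{Main results}\label{sec:main}

Throughout, $n\ge2$ and $m\ge2$,\footnote{The case $n=1$ follows by adding a dummy variable.} and $M\subset\R^m$ is an open set with boundary of class $C^{3,1}$. We fix a tubular neighborhood $\cN(\partial M)$ in which the signed distance $\rho$ (positive in $M$) is of class $C^{3,1}$, and we set $\nu:=\nabla\rho$. Since the results are local, we assume that $\rho$ and its derivatives up to order four are bounded in $\cN(\partial M)$. For a map $u$ with values in $\cN(\partial M)$ we write
\begin{equation}\label{eq:notation}
V:=\Pi\circ u,\quad w:=\rho\circ u,\quad N:=\nu\circ u,\quad g:=\sum_{j=1}^n\nabla^2\rho(u)(D_ju,D_ju).
\end{equation}

\subsection{The image map in arbitrary dimensions}

Our main result is the following.

\begin{thm}\label{thm:C21}
Let $u\in C\cap W^{1,2}(B_1;\cN(\partial M))$ be a distributional solution of \eqref{eq:main} in $B_1\subset\R^n$. Then $\Pi\circ u\in C^{2,1}_{loc}(B_1)$. If $|Du|\le L$ in $B_1$, then
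$$
\|D^3(\Pi\circ u)\|_{L^\infty(B_{1/2})}\le C,
$$
where $C$ depends only on $n$, $m$, $L$ and $\|\rho\|_{W^{4,\infty}(\cN(\partial M))}$.
\end{thm}

In particular, the constant does not see the geometry of the free boundary, and no convexity of the obstacle or lower bound on $|Du|$ is required. The theorem is optimal in two respects. The class $C^{2,1}$ cannot be replaced by $C^3$, by \cite[Example 2.10]{FKS}. The class $C^{3,1}$ of the target cannot be replaced by $C^{3,\sigma}$ with $\sigma<1$, by Example \ref{ex:target} below. Together with the partial regularity theory recalled above, Theorem \ref{thm:C21} extends \cite[Corollary 2.7]{FKS} from the plane to every dimension.

\begin{cor}\label{cor:C21}
Let $\partial M$ be smooth, let $u\in W^{1,2}(\Omega;\overline M)$ be a local constraint map, and let $S$ be its discontinuity set. Then $\Pi\circ u$ is locally of class $C^{2,1}$ in the open set $\{x\in\Omega\setminus S:u(x)\in\cN(\partial M)\}$.
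\end{cor}

\subsection{The image map at free boundary points}

Continuous solutions of \eqref{eq:main} are of class $C^1$ (see Theorem \ref{thm:known}), so we may define the \emph{contact set} and the \emph{free boundary} by
\begin{equation}\label{eq:Lambda}
\Lambda:=\{w=|Dw|=0\},\qquad\Gamma:=\partial\Lambda\cap B_1.
\end{equation}

\begin{defn}\label{def:reg}
A point $x_0\in\Gamma$ is \emph{regular} if $g(x_0)\neq0$ and $\Lambda$ has positive upper Lebesgue density at $x_0$. Otherwise it is \emph{singular}.
\end{defn}

If $u$ takes values in $\overline M$, then $\Lambda=\{u\in\partial M\}$, and by Caffarelli's dichotomy \cite{Caf} these notions are the same as in \cite{FKS}. We shall see that at a regular point $\Lambda$ has a measure-theoretic outer unit normal.

\begin{thm}\label{thm:exp}
Let $u$ be as in Theorem \ref{thm:C21}, and let $x_0\in\Gamma$.
\begin{enumerate}[(i)]
\item If $x_0$ is singular, then $D^2V$ is differentiable at $x_0$.
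\item If $x_0$ is regular, and $e$ is the outer unit normal to $\Lambda$ at $x_0$, then there is a polynomial map $Q$ of degree at most three such that
$$
V(x)=Q(x)-\frac{g(x_0)}{3}\big((x-x_0)\cdot e\big)_+^3\,D_eN(x_0)+o(|x-x_0|^3).
$$
\end{enumerate}
Consequently, $V$ fails to be three times differentiable at $x_0$ if and only if $x_0$ is regular and $D_eN(x_0)\ne0$.
\end{thm}

In \cite[Theorem 2.5]{FKS}, a cubic expansion with a H\"older remainder is obtained at those singular points where $w$ is pointwise $C^{2,\bar\sigma}$. Part (i) gives no rate, but it holds at all singular points.

\subsection{The contact set}

Both theorems come from a result on the scalar problem
\begin{equation}\label{eq:obs}
\Delta w=g\chi_{\{w\neq0\}}\quad\text{in }B_1,
\end{equation}
in which neither $w$ nor $g$ is assumed to have a sign. We use \eqref{eq:Lambda} and Definition \ref{def:reg} for this problem too, and $\triangle$ denotes the symmetric difference of sets.

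\begin{thm}\label{thm:contact}
Let $g\in C^{0,1}(B_1)$, let $w$ be a bounded solution of \eqref{eq:obs}, and let $x_0\in\Gamma\cap B_{1/2}$. Then there are $r_0\in[0,\frac14]$ and a unit vector $e$ such that the half-ball $H:=\{x\in B_{r_0}(x_0):(x-x_0)\cdot e<0\}$ satisfies
\begin{equation}\label{eq:contact}
|g(x_0)|\int_{\Lambda\triangle H}\frac{dx}{|x-x_0|^n}\le c\left(\|w\|_{L^\infty(B_1)}+\|g\|_{C^{0,1}(B_1)}\right),
\end{equation}
where $c$ depends only on $n$. Here $H=\emptyset$ if $r_0=0$.
\end{thm}

If $g(x_0)\ne0$, then \eqref{eq:contact} shows that $\Lambda\triangle H$ has density zero at $x_0$. Such a point is therefore regular exactly when $r_0>0$, and then $e$ is the outer normal to $\Lambda$. The essential feature of \eqref{eq:contact} is that $c$ does not depend on $r_0$. As a consequence, the Newtonian potential of $w$ gains two full derivatives.

\begin{cor}\label{cor:pot}
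Let $w$ and $g$ be as in Theorem \ref{thm:contact}, and let $\Phi$ be a bounded solution of $\Delta\Phi=w$ in $B_1$. Then, with $c$ depending only on $n$,
$$
\|\Phi\|_{C^{3,1}(B_{1/4})}\le c\left(\|\Phi\|_{L^\infty(B_1)}+\|w\|_{L^\infty(B_1)}+\|g\|_{C^{0,1}(B_1)}\right).
$$
\end{cor}

This does not follow from $w\in C^{1,1}$ alone. Indeed, if $q\ne0$ is a homogeneous harmonic polynomial of degree four, then $q\log|x|$ is not $C^{3,1}$ near the origin, although its Laplacian is $C^{1,1}$.

\subsection{Heuristic discussion of the proof}

Up to smoother terms, near a contact point $V$ is a linear combination of first derivatives of $\Phi$, where $\Delta\Phi=w$. Hence $D^3V$ is essentially a singular integral of $g\chi_\Lambda$ with an \emph{even} kernel. Such a kernel has zero integral over every hemisphere, a cancellation familiar from \cite{BC,MOV}. Thus the half-ball in Theorem \ref{thm:contact} contributes nothing, and the rest is bounded by \eqref{eq:contact}.

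To explain \eqref{eq:contact}, let $g\equiv1$ and $x_0=0$. By Weiss' monotonicity formula \cite{Wei}, at all but boundedly many dyadic scales $w$ is close either to a half-space solution or to a quadratic polynomial. Once the first alternative occurs, at a scale $r_0$, the classical theory controls all smaller scales. What has to be shown is that the densities of $\Lambda$ at the scales above $r_0$ have a bounded sum.

Let $P(r)$ be the average of $D^2w$ over $B_r$, corrected by a multiple of the identity so as to have trace one. Then
$$
rP'(r)=\fint_{\partial B_1}\chi_\Lambda(r\theta)\,(I-n\,\theta\otimes\theta)\,d\theta.
$$
When $w$ is close to $\frac12x\cdot P(r)x$, the vector $P(r)\theta$ is small at contact points, since $Dw$ vanishes there. So $\theta$ is almost orthogonal to the top eigenvector of $P(r)$. It follows that the largest eigenvalue of $P(r)$ increases with $\log r$ at a speed comparable to the density of $\Lambda$. As this eigenvalue is bounded, the densities are summable.

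Following the quadratic part of a solution across scales is an idea of Andersson, Shahgholian and Weiss \cite{ASW} and of Andersson, Lindgren and Shahgholian \cite{ALS}. At singular points, the drift of this quadratic part has been controlled through Monneau's formula \cite{Mon}, which Chen, Feng and Li \cite{CFL} extended to the no-sign problem, and through the iteration of Savin and Yu \cite{SY}. The step that we believe to be new is the differential inequality for the largest eigenvalue (Lemma \ref{lem:eigen}), which is valid whether or not the center is a singular point.

\subsection{Optimal regularity of the target: an example}

\begin{ex}\label{ex:target}
Define $f$ by $f(0)=f'(0)=0$ and $f''(s)=2+\sum_{k\ge1}4^{-k}\sin(2^ks)$. Then $f$ is convex, and $f'''$ is a Weierstrass function, which belongs to $C^{0,\sigma}$ for all $\sigma<1$ but is Lipschitz on no interval. Let $M:=\{y\in\R^2:y_2>-f(y_1)\}$. Let $\kappa$ be the unit speed curve with $\kappa(t)=(t,0)$ for $t\ge0$ that runs along $\partial M\cap\{y_1\le0\}$ for $t\le0$. The map equal to $\Pi(y)$ for $y_1\le0$ and to $(y_1,0)$ for $y_1\ge0$ retracts $\overline M$ onto this curve without increasing lengths. Hence every arc of $\kappa$ is a shortest path in $\overline M$, and by Fubini's theorem $u(x):=\kappa(x_1)$ is a local constraint map, with free boundary $\{x_1=0\}$.

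For $t>0$ we have $\Pi(t,0)=(s,-f(s))$, where $t=s+f(s)f'(s)$. If $t\mapsto s(t)$ were $C^{2,1}$ on an interval of $(0,\infty)$, the same would hold locally for its inverse, and so for $f'(s)=(t(s)-s)/f(s)$. This is false. Thus $\partial M$ is $C^{3,\sigma}$ for every $\sigma<1$, while $\Pi\circ u$ is not $C^{2,1}$ in any neighborhood of the origin.
\end{ex}

\section{Preliminary analysis}\label{sec:prelim}

\subsection{Notation and terminology}

We write $D$ for derivatives in $\R^n$ and $\nabla$ for derivatives in $\R^m$, and $\|f\|_{C^1(B_1)}:=\sup_{B_1}(|f|+|Df|)$. The \emph{half-space solutions} are the functions $h_e(x):=\frac12(x\cdot e)_+^2$ with $|e|=1$. The Newtonian potential of $f$ is normalized so that its Laplacian is $f$.

A solution of \eqref{eq:obs} is a function $w\in W^{2,2n}_{loc}(B_1)\subset C^1(B_1)$ that satisfies the equation almost everywhere. Since $Dw=0$ and $D^2w=0$ a.e.\ on $\{w=0\}$, the sets $\{w=0\}$ and $\Lambda$ differ by a null set, and
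\begin{equation}\label{eq:obs-re}
\Delta w=g\,(1-\chi_\Lambda)\quad\text{a.e.\ in }B_1.
\end{equation}

In $\cN(\partial M)$ we have
\begin{equation}\label{eq:geom}
id=\Pi+\rho\,\nu,\qquad\nu=\nu\circ\Pi,\qquad|\nu|=1,\qquad(\nabla\Pi)\nu=0,
\end{equation}
so $\nu$ and $\Pi$ are of class $C^{2,1}$. Moreover $A_y(\xi,\xi)=-\nabla^2\rho(y)(\xi,\xi)\nu(y)$. In the notation \eqref{eq:notation}, the system \eqref{eq:main} therefore reads
\begin{equation}\label{eq:main-re}
\Delta u=-gN\chi_{\{w=0\}}.
\end{equation}

\subsection{Known results}

Besides the standard linear theory (Schauder, $L^p$ and $BMO$ estimates, and the Harnack inequality), we use the following four facts.

\begin{thm}\label{thm:known}
\leavevmode
\begin{enumerate}[(a)]
\item {\rm(\cite{ALS})} If $g\in C^{0,\sigma}(B_1)$, $0<\sigma\le1$, and $w$ is a bounded solution of \eqref{eq:obs}, then
$$
\|w\|_{C^{1,1}(B_{3/4})}\le c(n,\sigma)\left(\|w\|_{L^\infty(B_1)}+\|g\|_{C^{0,\sigma}(B_1)}\right).
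$$
\item {\rm(\cite{CKS}, \cite[Chapter 3]{PSU})} A solution of $\Delta w=\chi_{\{w\ne0\}}$ in $\R^n$ that is homogeneous of degree two is either zero, a half-space solution, or a quadratic polynomial with $\Delta w=1$.
\item {\rm(\cite[Chapter 9]{GM}, see \cite[Lemma A.2]{FKS})} A continuous $W^{1,2}$ map whose distributional Laplacian is a function with $|\Delta u|\le C|Du|^2$ belongs to $W^{2,p}_{loc}$ for all $p<\infty$.
\item {\rm(Pointwise Schauder estimate, \cite{CZ,Han})} Let $Y\in W^{2,2n}(B_1)$ and let $\ell$ be affine. If $|Y|+|\ell|\le\lambda$ and $|\Delta Y-\ell|\le\lambda|x|^{3/2}$ a.e.\ in $B_1$, then there is a polynomial $Q$ of degree at most three with $|Q|\le c(n)\lambda$ and $|Y-Q|\le c(n)\lambda|x|^{7/2}$ in $B_{1/2}$.
\end{enumerate}
\end{thm}

We also need the usual barrier argument for the obstacle problem, see \cite{Caf} and \cite[Chapter 4]{PSU}, in the following form.

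\begin{lem}\label{lem:barrier}
Let $w$ solve \eqref{eq:obs} with $g\ge\frac12$, and let $\overline{B_s(y)}\subset B_1$. Suppose that $f\in C(\overline{B_s(y)})$ vanishes on $\Lambda$, that $\Delta f\le\frac14$ in $B_s(y)\setminus\Lambda$ in the sense of distributions, and that $f-w\ge-\frac{s^2}{8n}$ on $\partial B_s(y)$. Then $f(y)\ge w(y)$. Moreover, if $0\in\Gamma$, then
\begin{equation}\label{eq:nondeg}
\sup_{B_r}w\ge\frac{r^2}{32n},\quad\forall r\in(0,1].
\end{equation}
\end{lem}

\begin{proof}
The function $f-w+\frac1{8n}|x-y|^2$ is superharmonic in $B_s(y)\setminus\Lambda$, and it is nonnegative on $\Lambda$ and on $\partial B_s(y)$. Hence it is nonnegative at $y$.

If \eqref{eq:nondeg} fails, we apply this with $f=0$ and $s=r/2$, and get $w\le0$ in $B_{r/2}$. Since $w$ is subharmonic and $w(0)=0$, it vanishes in $B_{r/2}$. This contradicts $0\in\Gamma$.
\end{proof}

\section{Uniform estimate for the contact set}\label{sec:contact}

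This section is devoted to Theorem \ref{thm:contact}. We treat first the scales at which the solution is flat, then the remaining scales, and finally the possible smallness of $g(x_0)$.

\subsection{Flat solutions}

The next lemma is a version of the classical fact that flat free boundaries are $C^{1,\alpha}$, see \cite{Caf,CKS,PSU}. We include a proof because we need it with a variable coefficient and without a sign condition. Step 2 is a boundary Harnack argument in the spirit of \cite{DS}.

\begin{lem}\label{lem:flat}
There are $\eta_0\in(0,\frac18)$ and $c>0$, depending only on $n$, with the following property. Let $w$ solve \eqref{eq:obs}, with $0\in\Gamma$, $g(0)=1$ and $|Dg|\le\eta_0$. If $\|w-h_{e'}\|_{C^1(B_1)}\le\eta_0$ for some unit vector $e'$, then there is a unit vector $e$ such that
$$
\int_{B_1\cap(\Lambda\triangle\{x\cdot e<0\})}\frac{dx}{|x|^n}\le c.
$$
\end{lem}

\begin{proof}
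We may assume that $e'=e_n$. Write $x=(x',x_n)$ and $\cC:=\{\xi:\xi_n\ge|\xi'|\}$. All constants in this proof depend only on $n$. For every unit vector $\xi$, the function $D_\xi w$ vanishes on $\Lambda$ and satisfies $|\Delta D_\xi w|\le\eta_0$ in $B_1\setminus\Lambda$.

\setcounter{step}{0}
\begin{step}
Monotonicity and sign.
\end{step}

If $\xi\in\cC$ is a unit vector, then
$$
D_\xi w-w\ge\xi_n(x_n)_+-\tfrac12(x_n)_+^2-\eta_0\ge-\eta_0\quad\text{in }B_1.
$$
For $\eta_0\le\frac1{512n}$, Lemma \ref{lem:barrier} with $s=\frac18$ gives $D_\xi w\ge w$ in $B_{1/2}$.

Let $O:=B_{1/2}\cap\{x_n<-\frac18\}$. For $y\in O$ the function $h_{e_n}$ vanishes in $B_{1/8}(y)$, so the same argument applies to every unit vector $\xi$. Thus $|Dw|\le-w$ in $O$. By Gronwall's inequality, either $w\equiv0$ or $w<0$ throughout $O$. In the second case $\frac12|O|\le\int_O\Delta w\le\eta_0\mathcal H^{n-1}(\partial O)$, which is false for small $\eta_0$. So $w\equiv0$ in $O$.

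Given $x\in B_{1/4}$, we integrate $D_nw\ge w$ along the segment from $(x',-\frac14)\in O$ to $x$, and find $w(x)\ge0$. Hence, in $B_{1/4}$, we have $\Lambda=\{w=0\}$, the function $w$ is nondecreasing in all directions of $\cC$, and
\begin{equation}\label{eq:cone}
D_nw\ge w\ge0,\qquad|D_{x'}w|\le D_nw.
\end{equation}

\begin{step}
Decay of oscillation.
\end{step}

Fix $i<n$. For $r\le\frac14$, let $a(r)$ and $b(r)$ be the infimum and the supremum of $D_iw/D_nw$ over $B_r\setminus\Lambda$, and let $\omega(r):=b(r)-a(r)$. By \eqref{eq:cone}, $-1\le a(r)\le b(r)\le1$. We claim that, for some constant $T>1$,
\begin{equation}\label{eq:osc}
\omega(r)\le\left(1-\frac1T\right)\omega(5r)+8Tr,\quad\forall r\in\left(0,\frac1{20}\right].
\end{equation}

By Theorem \ref{thm:known}(a), $|D^2w|\le c_1$ in $B_{3/4}$, with $c_1\ge1$. Put $\tau:=\frac1{32nc_1}$ and
$$
U:=\{x\in\overline{B_{2r}}:\dist(x,\Lambda)\ge\tau r\}.
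$$
Since $0\in\Lambda$, in $\overline{B_{2r}}$ we have $rD_nw+w\le2c_1r\dist(\cdot,\Lambda)$. Therefore
\begin{equation}\label{eq:upper}
rD_nw+w\le4c_1r^2\ \text{ in }U,\qquad rD_nw+w\le\frac{r^2}{8n}\ \text{ in }\overline{B_{2r}}\setminus U.
\end{equation}
By \eqref{eq:nondeg} there is $\bar x\in\overline{B_r}$ with $|Dw(\bar x)|\ge\frac r{32n}$. Then $\bar x\in U$, and $D_nw(\bar x)\ge\frac r{64n}$ by \eqref{eq:cone}.

If $x\in U$, then $w>0$ in $B_{\tau r}(x)$ and $4re_n-x\in\cC$. By monotonicity, the $\tau r$-neighborhood of the segment from $x$ to $4re_n$ lies in $B_{5r}\setminus\Lambda$. The Harnack inequality along two such segments yields a constant $c_2\ge1$ such that
\begin{equation}\label{eq:harnack}
\phi(\bar x)\le c_2\Big(\inf_U\phi+r^2\|\Delta\phi\|_{L^\infty(B_{5r}\setminus\Lambda)}\Big)
\end{equation}
for every nonnegative continuous $\phi$ with bounded Laplacian in $B_{5r}\setminus\Lambda$.

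Set $T:=1024\,nc_1c_2$. If $\omega(5r)\le8Tr$, then \eqref{eq:osc} is clear. Otherwise consider
$$
\phi_1:=\frac{D_iw-a(5r)D_nw}{\omega(5r)},\qquad\phi_2:=\frac{b(5r)D_nw-D_iw}{\omega(5r)}.
$$
These functions are nonnegative in $B_{5r}$, vanish on $\Lambda$, and satisfy $|\Delta\phi_j|\le\frac1{8Tr}$ outside $\Lambda$. As $\phi_1+\phi_2=D_nw$, one of them, which we call $\phi$, has $\phi(\bar x)\ge\frac r{128n}$. By \eqref{eq:harnack},
$$
T\phi\ge8c_1r-\frac r8\ge4c_1r\quad\text{in }U.
$$
Let $f:=r(T\phi-D_nw)$. By \eqref{eq:upper}, $f-w\ge-\frac{r^2}{8n}$ in $\overline{B_{2r}}$. Also $f=0$ on $\Lambda$, and $\Delta f\le\frac18+\eta_0\le\frac14$ outside $\Lambda$. Lemma \ref{lem:barrier} with $s=r$ gives $f\ge w\ge0$ in $B_r$, that is, $\phi\ge D_nw/T$ in $B_r$. This means that $a(r)\ge a(5r)+\omega(5r)/T$ or $b(r)\le b(5r)-\omega(5r)/T$, and \eqref{eq:osc} follows.

\begin{step}
Conclusion.
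\end{step}

Iterating \eqref{eq:osc}, we get $\omega(r)\le cr^\alpha$ for some $\alpha\in(0,1)$. Since this holds for each $i<n$, there is a vector $\zeta=(\zeta',1)$ such that
$$
|Dw(x)-D_nw(x)\,\zeta|\le c_3|x|^\alpha D_nw(x),\quad\forall x\in B_{1/4}.
$$
Let $x\in B_{1/4}$. If $x\cdot\zeta<-c_3|x|^{1+\alpha}$, then $w$ is nonincreasing along the segment from $0$ to $x$, so $x\in\Lambda$. If $x\cdot\zeta>c_3|x|^{1+\alpha}$, we use $0\in\Gamma$ to pick $y\notin\Lambda$ with $|y|<|x|$ and $(x-y)\cdot\zeta>c_3|x|^\alpha|x-y|$. Then $w$ is nondecreasing along the segment from $y$ to $x$, so $x\notin\Lambda$. Thus, with $e:=\zeta/|\zeta|$,
$$
B_{1/4}\cap(\Lambda\triangle\{x\cdot e<0\})\subset\{|x\cdot e|\le c_3|x|^{1+\alpha}\}.
$$
The set on the right occupies a fraction at most $cr^\alpha$ of each sphere $\partial B_r$, and the lemma follows.
\end{proof}

\subsection{The scales above flatness}

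In this subsection, $w\in C^{1,1}(\overline{B_1})$ is a solution of \eqref{eq:obs} such that
\begin{equation}\label{eq:norm}
0\in\Gamma,\qquad g(0)=1,\qquad|Dg|\le\tfrac12,
\end{equation}
and, for some $K\ge1$,
\begin{equation}\label{eq:BMO}
\fint_{B_r}\Big|D^2w-\fint_{B_r}D^2w\Big|^{2n}dx\le K^{2n},\quad\forall r\in(0,1].
\end{equation}
The letter $c$ denotes constants that depend only on $n$ and $K$. It will be important that they do not depend on $\|D^2w\|_{L^\infty}$. Our goal is the following.

\begin{prop}\label{prop:contact}
Assume \eqref{eq:norm} and \eqref{eq:BMO}. Then there are $r_0\in[0,1]$ and a unit vector $e$ such that $H:=B_{r_0}\cap\{x\cdot e<0\}$ satisfies
$$
\int_{\Lambda\triangle H}\frac{dx}{|x|^n}\le c\left(1+\|D^2w\|_{L^\infty(B_1)}\right).
$$
\end{prop}

For $r\in(0,1]$ define the symmetric matrix
$$
P(r):=\fint_{B_r}D^2w\,dx+\frac1n\Big(1-\fint_{B_r}\Delta w\,dx\Big)I,\qquad\tr P(r)=1,
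$$
and the following functions on $\overline{B_1}$:
\begin{gather*}
w_r(x):=\frac{w(rx)}{r^2},\qquad p_r(x):=\frac12\,x\cdot P(r)x,\qquad v_r:=w_r-p_r,\\
z_r:=x\cdot Dw_r-2w_r=x\cdot Dv_r-2v_r.
\end{gather*}
The average of $D^2v_r$ over $B_1$ is a multiple of $I$, and it is bounded because $0\le\Delta w\le\frac32$. Since $v_r(0)=|Dv_r(0)|=0$, assumption \eqref{eq:BMO} and Morrey's inequality give
\begin{equation}\label{eq:vr}
\|v_r\|_{W^{2,2n}(B_1)}+\|v_r\|_{C^{1,1/2}(\overline{B_1})}+\|z_r\|_{L^\infty(B_1)}\le c.
\end{equation}

We first use Weiss' formula \cite{Wei} to show that $w$ is almost homogeneous at most scales.

\begin{lem}\label{lem:weiss}
We have $\displaystyle\int_0^1\|z_r\|_{L^2(B_1)}^2\,\frac{dr}r\le c$.
\end{lem}

\begin{proof}
Let
$$
W(r):=\int_{B_1}\left(|Dw_r|^2+2w_r\right)-2\int_{\partial B_1}w_r^2.
$$
As $\Delta p_r=1$ and $x\cdot Dp_r=2p_r$, an integration by parts gives
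$$
W(r)=\int_{B_1}p_r+\int_{B_1}|Dv_r|^2-2\int_{\partial B_1}v_r^2.
$$
The first term depends only on $\tr P(r)=1$. Hence $|W|\le c$ by \eqref{eq:vr}.

The function $W$ is locally Lipschitz in $(0,1]$. Since $r\partial_rw_r=z_r$, for a.e.\ $r$ we have
$$
rW'(r)=2\int_{\partial B_1}z_r^2+2\int_{B_1}(1-\Delta w_r)z_r.
$$
On the contact set of $w_r$ we have $z_r=0$, and outside it $|1-\Delta w_r|\le r$. So the last term is at least $-cr$, and we get $\int_0^1\int_{\partial B_1}z_r^2\,\frac{dr}r\le c$. Finally, $z_r(tx)=t^2z_{rt}(x)$, whence $\int_{B_1}z_r^2=\int_0^1t^{n+3}\int_{\partial B_1}z_{rt}^2\,dt$. The lemma follows from Fubini's theorem.
\end{proof}

\begin{lem}\label{lem:dich}
For every $\eta\in(0,1)$ there is $\delta\in(0,\eta)$, depending only on $n$, $K$ and $\eta$, such that if $r\le\delta$ and $\|z_r\|_{L^2(B_1)}\le\delta$, then at least one of the following holds:
\begin{enumerate}[(i)]
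\item $\|v_r\|_{C^1(B_1)}\le\eta$;
\item $\|w_r-h_e\|_{C^1(B_1)}\le\eta$ for some unit vector $e$.
\end{enumerate}
\end{lem}

\begin{proof}
Otherwise there are solutions satisfying \eqref{eq:norm} and \eqref{eq:BMO}, and radii $r_k\to0$, for which both alternatives fail and $\|z_{r_k}\|_{L^2(B_1)}\to0$. Denote by $w^k$, $v^k$, $P^k$ the corresponding objects at scale $r_k$, and by $g^k$ and $\Lambda^k$ the coefficient and the contact set of $w^k$ in $B_1$. Then $g^k\to1$ uniformly. By \eqref{eq:vr}, along a subsequence, $v^k\to v$ in $C^1(\overline{B_1})$ and weakly in $W^{2,2n}(B_1)$. The limit is homogeneous of degree two, and $\fint_{B_1}D^2v$ is a multiple of $I$.

If $v$ were harmonic, it would be a homogeneous quadratic polynomial whose Hessian is a trace-free multiple of $I$. Then $v=0$, and (i) would hold for large $k$. So $v$ is not harmonic.

Suppose that $|P^k|\to\infty$ along a subsequence. Since $D^2v^k=-P^k$ a.e.\ on $\Lambda^k$, the bound \eqref{eq:vr} forces $|\Lambda^k|\to0$. Then $\Delta v^k=g^k-1-g^k\chi_{\Lambda^k}\to0$ in $L^1(B_1)$, and $v$ is harmonic, which we have excluded.

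We may thus assume that $P^k$ converges. Then $w^k$ converges in $C^1(\overline{B_1})$ to a function $\bar w\in W^{2,2n}(B_1)$ that is homogeneous of degree two. In the open set $\{\bar w\ne0\}$ we have $\Delta\bar w=1$, by uniform convergence, while $\Delta\bar w=0$ a.e.\ on $\{\bar w=0\}$. So Theorem \ref{thm:known}(b) applies to the homogeneous extension of $\bar w$. By \eqref{eq:nondeg}, $\bar w\not\equiv0$. It is not a polynomial with $\Delta\bar w=1$, since $\Delta v=\Delta\bar w-1$. Hence it is a half-space solution, and (ii) holds for large $k$, a contradiction.
\end{proof}

We come to the key step. Let $\mu(r)$ be the largest eigenvalue of $P(r)$, and let
$$
\beta(r):=\fint_{\partial B_1}\chi_\Lambda(r\theta)\,d\theta
$$
be the fraction of $\partial B_r$ covered by the contact set.

\begin{lem}\label{lem:eigen}
The function $\mu$ is locally Lipschitz in $(0,1]$, and $|r\mu'(r)|\le c$ a.e. Moreover, for a.e.\ $r$ such that $\|v_r\|_{C^1(B_1)}\le(2n^3)^{-1/2}$,
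\begin{equation}\label{eq:key}
r\mu'(r)\ge\frac12\beta(r)-cr.
\end{equation}
\end{lem}

\begin{proof}
Given $0<s<r<1$, let $\psi$ be the Newtonian potential of $|B_r|^{-1}\chi_{B_r}-|B_s|^{-1}\chi_{B_s}$. It is a radial $C^{1,1}$ function that vanishes outside $B_r$. The trace-free part of $D^2\psi$ is zero in $B_s$, and in $B_r\setminus B_s$ it equals
$$
\frac{n\,\theta\otimes\theta-I}{\mathcal H^{n-1}(\partial B_1)\,|x|^n},\qquad\theta:=\frac x{|x|}.
$$
Taking trace-free parts in the identity $\int D^2w\,\Delta\psi=\int\Delta w\,D^2\psi$, we obtain
$$
P(r)-P(s)=\int_s^r\fint_{\partial B_1}\Delta w(t\theta)\,(n\,\theta\otimes\theta-I)\,d\theta\,\frac{dt}t.
$$
Thus $P$ and $\mu$ are locally Lipschitz, and $|r\mu'|\le c$. By \eqref{eq:obs-re} and \eqref{eq:norm}, $|\Delta w-(1-\chi_\Lambda)|\le|x|$. Since $n\,\theta\otimes\theta-I$ has mean zero on $\partial B_1$, for a.e.\ $r$ we get
\begin{equation}\label{eq:Pprime}
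\Big|rP'(r)-\fint_{\partial B_1}\chi_\Lambda(r\theta)\,(I-n\,\theta\otimes\theta)\,d\theta\Big|\le cr.
\end{equation}

Fix such an $r<1$ at which $\mu$ is also differentiable, and let $\xi$ be a unit vector with $P(r)\xi=\mu(r)\xi$. The function $t\mapsto\mu(t)-\xi\cdot P(t)\xi$ is nonnegative and vanishes at $t=r$. Hence $\mu'(r)=\xi\cdot P'(r)\xi$, and \eqref{eq:Pprime} yields
\begin{equation}\label{eq:muprime}
r\mu'(r)\ge\fint_{\partial B_1}\chi_\Lambda(r\theta)\left(1-n(\theta\cdot\xi)^2\right)d\theta-cr.
\end{equation}
If $r\theta\in\Lambda$, then $Dw_r(\theta)=0$, that is, $P(r)\theta=-Dv_r(\theta)$. Moreover $\mu(r)\ge\frac1n$, because $\tr P(r)=1$. Therefore
$$
|\theta\cdot\xi|=\frac{|\xi\cdot P(r)\theta|}{\mu(r)}\le n\|v_r\|_{C^1(B_1)}.
$$
Under our assumption on $v_r$, this gives $n(\theta\cdot\xi)^2\le\frac12$, and \eqref{eq:key} follows from \eqref{eq:muprime}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:contact}]
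Let $\eta:=\min\{\eta_0,(2n^3)^{-1/2}\}$, with $\eta_0$ from Lemma \ref{lem:flat}, and let $\delta$ be given by Lemma \ref{lem:dich}. By Lemma \ref{lem:weiss}, the set
$$
\cB:=(\delta,1)\cup\{r\in(0,\delta]:\|z_r\|_{L^2(B_1)}>\delta\}
$$
satisfies $\int_\cB\frac{dr}r\le c$. The set of $r\in(0,\delta]$ for which alternative (ii) of Lemma \ref{lem:dich} holds is relatively closed. Let $r_0$ be its maximum, or $r_0:=0$ if it is empty.

\setcounter{step}{0}
\begin{step}
Estimate outside $B_{r_0}$.
\end{step}

For $r\in(r_0,1)\setminus\cB$, alternative (i) holds. Hence Lemma \ref{lem:eigen} and $\beta\le1$ give
$$
\beta(r)\le2r\mu'(r)+cr+c\chi_\cB(r)\quad\text{for a.e. }r\in(r_0,1).
$$
We divide by $r$, integrate over $(s,1)$, and let $s\downarrow r_0$. As $0<\mu\le c(1+\|D^2w\|_{L^\infty(B_1)})$, we arrive at
$$
\int_{\Lambda\setminus B_{r_0}}\frac{dx}{|x|^n}=\mathcal H^{n-1}(\partial B_1)\int_{r_0}^1\beta(r)\,\frac{dr}r\le c\left(1+\|D^2w\|_{L^\infty(B_1)}\right).
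$$
If $r_0=0$, this finishes the proof.

\begin{step}
Estimate inside $B_{r_0}$.
\end{step}

If $r_0>0$, then $w_{r_0}$ solves \eqref{eq:obs} with coefficient $g(r_0\,\cdot)$, whose Lipschitz constant is at most $\delta\le\eta_0$. Thus Lemma \ref{lem:flat} applies to $w_{r_0}$ and provides the vector $e$. Since the measure $|x|^{-n}dx$ is invariant under dilations, the set $B_{r_0}\cap(\Lambda\triangle H)$ contributes at most $c$.
\end{proof}

\subsection{Degenerate coefficients}

When $g(x_0)$ is small, dividing $w$ by $g(x_0)$ may make its Hessian large. This is harmless, because Proposition \ref{prop:contact} is linear in $\|D^2w\|_{L^\infty}$.

\begin{proof}[Proof of Theorem \ref{thm:contact}]
Here $c$ depends only on $n$. The region outside $B_{1/4}(x_0)$ contributes at most $c|g(x_0)|$ to \eqref{eq:contact}. We map $B_{1/4}(x_0)$ onto $B_1$ and multiply $(w,g)$ by a suitable constant, possibly negative. By Theorem \ref{thm:known}(a), we may then assume that $x_0=0$, that $w\in C^{1,1}(\overline{B_1})$, and that
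$$
|D^2w|\le1,\qquad|Dg|\le1,\qquad\gamma:=g(0)\in[0,1].
$$
We have to find a half-ball $H\subset B_1$ with $\gamma\int_{\Lambda\triangle H}|x|^{-n}dx\le c$. If $\gamma=0$, take $H=\emptyset$. Otherwise let $s:=\gamma^2/2$ and
$$
\tilde w(x):=\frac{w(sx)}{\gamma s^2},\qquad\tilde g(x):=\frac{g(sx)}\gamma.
$$
This pair satisfies \eqref{eq:obs} and \eqref{eq:norm}, and $|D^2\tilde w|\le1/\gamma$.

Let us check \eqref{eq:BMO}. Write $w=w'+w''$, where $w'$ is the Newtonian potential of $\chi_{B_\gamma}\Delta w$. Since $|\Delta w|\le2\gamma$ in $B_\gamma$, the Calder\'on--Zygmund theory gives
$$
[D^2w']_{BMO(\R^n)}\le c\gamma,\qquad\fint_{B_\gamma}|D^2w'|^2\,dx\le c\gamma^2.
$$
The function $w''$ is harmonic in $B_\gamma$, and $\fint_{B_\gamma}|D^2w''|^2\le c$. So $|D^3w''|\le c/\gamma$ in $B_{\gamma/2}\supset B_s$, and the oscillation of $D^2w''$ over $B_s$ is at most $cs/\gamma\le c\gamma$. By the John--Nirenberg inequality, $\tilde w$ satisfies \eqref{eq:BMO} with $K=K(n)$.

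We apply Proposition \ref{prop:contact} to $\tilde w$ and scale back. This gives a half-ball $H\subset B_s$ such that
$$
\gamma\int_{\Lambda\triangle H}\frac{dx}{|x|^n}\le c\gamma\Big(1+\frac1\gamma\Big)+\gamma\int_{B_1\setminus B_s}\frac{dx}{|x|^n}\le c+c\gamma\log\frac2{\gamma^2}\le c,
$$
as required.
\end{proof}

\section{Regularity of the projected image}\label{sec:proj}

\subsection{The potential of the distance part}

In this subsection, $w$ and $g$ are as in Theorem \ref{thm:contact}, and
$$
\lambda:=\|w\|_{L^\infty(B_1)}+\|g\|_{C^{0,1}(B_1)}.
$$
Let $x_0\in\Gamma\cap B_{1/2}$, and let $H$ be its half-ball. By \eqref{eq:obs-re}, \eqref{eq:contact} and the Lipschitz continuity of $g$, we can write
\begin{equation}\label{eq:split}
\Delta w=g(x_0)(1-\chi_H)+F,\qquad\|F\|_{L^\infty(B_1)}+\int_{B_1}\frac{|F(y)|}{|y-x_0|^n}\,dy\le c\lambda.
\end{equation}

\begin{lem}\label{lem:SIO}
Let $k\in C^1(\R^n\setminus\{0\})$ be even, homogeneous of degree $-n$, and of mean zero on $\partial B_1$. Then
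$$
T_\e(x):=\int_{B_1\setminus B_\e(x)}k(x-y)\Delta w(y)\,dy
$$
satisfies $|T_\e(x)|\le c\lambda$ for all $x\in B_{1/4}$ and $\e>0$, where $c$ depends only on $n$ and $k$.
\end{lem}

\begin{proof}
Consider first a point $x_0\in\Gamma\cap B_{1/2}$. Being even and of mean zero, $k$ has zero integral over every hemisphere. Hence $k(x_0-\cdot)(1-\chi_H)$ has zero integral over each sphere $\partial B_t(x_0)$ with $t<\frac12$. Together with \eqref{eq:split}, this gives $|T_\e(x_0)|\le c\lambda$ for all $\e>0$.

Now let $x\in B_{1/4}$ and $d:=\min\{\dist(x,\Gamma),\frac14\}$. In $B_d(x)$ we have either $\Delta w\equiv0$ or $\Delta w\equiv g$. As $g$ is Lipschitz and $k$ has mean zero, $|T_\e(x)-T_d(x)|\le c\lambda$ for $\e<d$. The case $\e\ge\frac14$ is trivial, so it remains to treat $d\le\e<\frac14$. In this case there is $x_0\in\Gamma\cap B_{1/2}$ with $|x-x_0|=d$, and
$$
|T_\e(x)-T_{2\e}(x_0)|\le c\lambda\int_{B_{3\e}\setminus B_\e}\frac{dy}{|y|^n}+c\lambda\int_{\R^n\setminus B_{2\e}}\frac{d}{|y|^{n+1}}\,dy\le c\lambda.
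$$
The first part of the proof now concludes the argument.
\end{proof}

Let $E$ be the radial fundamental solution of $\Delta^2$ in $\R^n$. It is a multiple of $|x|^{4-n}$ if $n\ne2,4$, and of $|x|^{4-n}\log|x|$ if $n=2,4$. In all cases, each third-order derivative $G$ of $E$ is odd, homogeneous of degree $1-n$, and smooth away from the origin. The components of $DG$ are thus even and homogeneous of degree $-n$. They have mean zero on $\partial B_1$, as one sees from the divergence theorem in $B_2\setminus B_1$, where the two boundary terms cancel by homogeneity.

\begin{proof}[Proof of Corollary \ref{cor:pot}]
Let $f:=\chi_{B_1}\Delta w$. The function $E*f$ and its derivatives up to order three are bounded by $c\lambda$ in $B_1$. Its third derivatives are of the form $G*f$, with $G$ as above. By Lemma \ref{lem:SIO} and Lemma \ref{lem:pot}(i), they are Lipschitz in $B_{1/4}$, with constant $c\lambda$. The difference $\Phi-E*f$ is biharmonic in $B_1$, so it is controlled by interior estimates.
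\end{proof}

\begin{lem}\label{lem:Phi-exp}
Let $\Phi$ be as in Corollary \ref{cor:pot}, and suppose that $0\in\Gamma$. Set $\Phi_0:=0$ if the origin is singular, and $\Phi_0(x):=\frac{g(0)}{24}(x\cdot e)_+^4$ if it is regular with outer normal $e$. Then $D^3(\Phi-\Phi_0)$ is differentiable at the origin.
\end{lem}

\begin{proof}
Use \eqref{eq:split} with $x_0=0$, and extend $F$ by zero outside $B_1$. If the origin is singular, then $g(0)=0$ or $H=\emptyset$, so $g(0)(1-\chi_H)$ is constant. If it is regular, then $g(0)(1-\chi_H)=\Delta^2\Phi_0$ near the origin. In both cases $\Delta^2(\Phi-\Phi_0-E*F)$ is constant near the origin, and so $\Phi-\Phi_0-E*F$ is smooth there. By Lemma \ref{lem:pot}(ii), $D^3(E*F)$ is differentiable at the origin.
\end{proof}

\subsection{Optimal regularity}

We now return to the system \eqref{eq:main} and to the notation \eqref{eq:notation}. By Theorem \ref{thm:known}(c), continuous solutions are locally Lipschitz. The system is invariant under translations and dilations of the domain. Hence, by a covering argument, we may assume from now on that $u$ is a solution in $B_2$ with $|Du|\le L$, and it suffices to bound $D^3V$ in $B_{1/32}$. After a translation of the target, $u(0)=0$. The letter $C$ denotes constants with the dependence stated in Theorem \ref{thm:C21}.

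For smooth targets, the next lemma is contained in \cite[Section 4 and Appendix A]{FKS}. We repeat the argument to keep track of the regularity of $\partial M$.

\begin{lem}\label{lem:basic}
The pair $(w,g)$ solves \eqref{eq:obs}, and
\begin{multline*}
\|u\|_{C^{1,1}(B_1)}+\|w\|_{C^{1,1}(B_1)}+\|N\|_{C^{1,1}(B_1)}\\
+\|g\|_{C^{1,1/2}(B_1)}+\|V\|_{W^{3,2n}(B_1)}\le C.
\end{multline*}
\end{lem}

\begin{proof}
All the spaces below are local in $B_2$, and each inclusion comes with an interior estimate. As $\Delta u$ is bounded, $u\in W^{2,2n}\subset C^{1,1/2}$. By the chain rule, \eqref{eq:geom} and \eqref{eq:main-re},
$$
\Delta w=N\cdot\Delta u+g=g\chi_{\{w\ne0\}},\qquad\Delta V=\sum_j\nabla^2\Pi(u)(D_ju,D_ju).
$$
Both $g$ and $\Delta V$ belong to $C^{0,1/2}$. Hence $w\in C^{1,1}$ by Theorem \ref{thm:known}(a), and $V\in C^{2,1/2}$ by the Schauder theory. It follows that $N=\nu\circ V\in C^{2,1/2}$ and $u=V+wN\in C^{1,1}$. Then $\Delta V$ is Lipschitz, and so $V\in W^{3,2n}$. Finally, since $N\cdot D_jN=0$,
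$$
g=\sum_jD_jN\cdot D_ju=\sum_jD_jN\cdot D_jV+w|DN|^2,
$$
which belongs to $C^{1,1/2}$.
\end{proof}

Let $\Phi$ be the Newtonian potential of $w\chi_{B_1}$. By Lemma \ref{lem:basic} and Corollary \ref{cor:pot},
\begin{equation}\label{eq:Phi}
\|\Phi\|_{C^{3,1}(B_{1/4})}\le C.
\end{equation}
At contact points, $\Phi$ accounts for the whole non-polynomial part of $V$ up to order three.

\begin{lem}\label{lem:reduce}
For each $x_0\in\Lambda\cap B_{1/8}$ there is a polynomial map $Q_{x_0}$ of degree at most three, with coefficients bounded by $C$, such that
$$
\Big|V(x)-Q_{x_0}(x)+2\sum_jD_j\Phi(x)\,D_jN(x_0)\Big|\le C|x-x_0|^{7/2},\quad\forall x\in B_{1/8}(x_0).
$$
\end{lem}

\begin{proof}
Let $N_0$ be the first-order Taylor polynomial of $N$ at $x_0$. By Lemma \ref{lem:basic} and $x_0\in\Lambda$,
\begin{equation}\label{eq:quad}
|w|+|N-N_0|\le C|x-x_0|^2\quad\text{in }B_1.
\end{equation}
Set
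$$
Y:=u-wN_0+2\sum_jD_j\Phi\,D_jN(x_0).
$$
In $\Delta Y$ the terms containing $Dw$ cancel. So \eqref{eq:obs-re} and \eqref{eq:main-re} give
$$
\Delta Y=-gN\chi_\Lambda-g(1-\chi_\Lambda)N_0=-gN_0-g\chi_\Lambda(N-N_0).
$$
Since $gN_0\in C^{1,1/2}$, it follows from \eqref{eq:quad} that $\Delta Y$ differs from an affine map, bounded by $C$, by at most $C|x-x_0|^{3/2}$. Theorem \ref{thm:known}(d), applied in $B_{1/4}(x_0)$, provides $Q_{x_0}$ with $|Y-Q_{x_0}|\le C|x-x_0|^{7/2}$ in $B_{1/8}(x_0)$. It remains to note that $V=u-wN$ differs from $u-wN_0$ by at most $C|x-x_0|^4$, again by \eqref{eq:quad}.
\end{proof}

We can now prove the two theorems on the image map.

\begin{proof}[Proof of Theorem \ref{thm:C21}]
Since $V\in W^{3,2n}(B_1)$, it is enough to show that $|D^3V|\le C$ a.e.\ in $B_{1/32}$. By Lemma \ref{lem:reduce} and \eqref{eq:Phi}, for each $x_0\in\Lambda\cap B_{1/8}$ there is a polynomial map $q_{x_0}$ of degree at most two such that
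\begin{equation}\label{eq:cubic}
|V(x)-q_{x_0}(x)|\le C|x-x_0|^3,\quad\forall x\in B_{1/8}(x_0).
\end{equation}

\setcounter{step}{0}
\begin{step}
Estimate on $\Lambda$.
\end{step}

As $D^2V\in W^{1,2n}$, it is differentiable almost everywhere, and its classical and weak derivatives agree a.e. At a point $x_0\in\Lambda\cap B_{1/8}$ of differentiability, Taylor's formula and \eqref{eq:cubic} give $|D^3V(x_0)|\le C$.

\begin{step}
Estimate outside $\Lambda$.
\end{step}

The map $u$ is harmonic in $B_1\setminus\Lambda$. We differentiate the identity
$$
D_{ij}V=\nabla\Pi(u)D_{ij}u+\nabla^2\Pi(u)(D_iu,D_ju)
$$
there. Since $\Pi\in C^{2,1}$ and $u\in C^{1,1}$, we find
\begin{equation}\label{eq:D3V}
|D^3V-\nabla\Pi(u)D^3u|\le C\quad\text{a.e.\ in }B_1\setminus\Lambda.
\end{equation}
Let $x\in B_{1/32}\setminus\Lambda$ and $d:=\min\{\dist(x,\Lambda),\frac1{32}\}$. As $D^2u$ is harmonic and bounded by $C$ in $B_d(x)$, we have $|D^3u(x)|\le C/d$. This is enough if $d=\frac1{32}$.

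Otherwise, take $x_0\in\Lambda$ with $|x-x_0|=d$, and let $J:=\nabla\Pi(u(x_0))$. By \eqref{eq:geom}, $JN(x_0)=0$. Hence \eqref{eq:quad} and \eqref{eq:cubic} give
$$
|Ju-Jq_{x_0}|\le|J(V-q_{x_0})|+|w|\,|J(N-N(x_0))|\le Cd^3\quad\text{in }B_d(x).
$$
The map $Ju-Jq_{x_0}$ has constant Laplacian in $B_d(x)$, so it is biharmonic, and interior estimates yield $|JD^3u(x)|\le C$. Therefore
$$
|\nabla\Pi(u(x))D^3u(x)|\le|JD^3u(x)|+Cd\,|D^3u(x)|\le C.
$$
In view of \eqref{eq:D3V}, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exp}]
The statement is invariant under translations and dilations, so we may assume that $x_0=0$ and that we are in the setting above. Let $\Phi_0$ be as in Lemma \ref{lem:Phi-exp}. By that lemma, $D(\Phi-\Phi_0)$ agrees with a polynomial map of degree at most three, up to $o(|x|^3)$. Lemma \ref{lem:reduce} then provides a polynomial map $Q$ of degree at most three such that
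$$
R:=V-Q+2\sum_jD_j\Phi_0\,D_jN(0)=o(|x|^3).
$$
At a regular point,
$$
2\sum_jD_j\Phi_0(x)\,D_jN(0)=\frac{g(0)}3(x\cdot e)_+^3\,D_eN(0),
$$
which proves (ii).

By Theorem \ref{thm:C21}, the maps $r^{-3}R(r\,\cdot)$ have uniformly bounded third derivatives in $B_1$ for small $r$. They tend to zero uniformly as $r\to0$, and hence, by interpolation, in $C^2(\overline{B_1})$. This means that $D^2R(x)=o(|x|)$. If the origin is singular, or if it is regular and $D_eN(0)=0$, then $V=Q+R$, and so $D^2V$ is differentiable at the origin. This proves (i). In the remaining case, (ii) shows that $V$ has no third-order Taylor expansion at the origin.
\end{proof}

\appendix

\section{An estimate for weakly singular potentials}\label{app:pot}

We record a standard computation.

\begin{lem}\label{lem:pot}
Let $G\in C^2(\R^n\setminus\{0\})$ be homogeneous of degree $1-n$, and let $f\in L^\infty(\R^n)$ have compact support. For $x,h\in\R^n$, $h\ne0$, set
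$$
\mathcal E(x,h):=G*f(x+h)-G*f(x)-h\cdot\int_{\R^n\setminus B_{2|h|}(x)}DG(x-y)f(y)\,dy.
$$
\begin{enumerate}[(i)]
\item We have $|\mathcal E(x,h)|\le c|h|\,\|f\|_{L^\infty}$, where $c$ depends only on $n$ and $G$.
\item If $\int|f(y)|\,|y|^{-n}\,dy<\infty$, then $G*f$ is differentiable at the origin.
\end{enumerate}
\end{lem}

\begin{proof}
We may take $x=0$. We estimate the two kernels separately in $B_{2|h|}$, and use Taylor's formula outside this ball. This gives
\begin{align*}
|\mathcal E(0,h)|&\le c\int_{B_{2|h|}}\left(|h-y|^{1-n}+|y|^{1-n}\right)|f|\,dy+c|h|^2\int_{\R^n\setminus B_{2|h|}}\frac{|f|}{|y|^{n+1}}\,dy\\
&\le c|h|\Big(\fint_{B_{2|h|}}|f|^{2n}\,dy\Big)^{\frac1{2n}}+c|h|\int_{\R^n\setminus B_{2|h|}}\frac{|h|}{|y|}\,\frac{|f|}{|y|^n}\,dy,
\end{align*}
where the second line follows from H\"older's inequality and $\frac{2n(n-1)}{2n-1}<n$. This proves (i).

Under the assumption of (ii), $\fint_{B_r}|f|\to0$ as $r\to0$. Since $f$ is bounded, the first term on the last line is $o(|h|)$. So is the second, by dominated convergence. Finally, the integral in the definition of $\mathcal E(0,h)$ tends to the absolutely convergent integral $\int DG(-y)f(y)\,dy$, which is therefore the gradient of $G*f$ at the origin.
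\end{proof}

\end{document}
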